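# Sharp global Strichartz estimates for the Dirac–Coulomb equation and the hydrogen atom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the global-in-time Strichartz estimates satisfied by the three-dimensional Dirac–Coulomb equation, for every mass $m\ge0$ and every charge $0<|\nu|\le1$. On the continuous subspace, the free $L^p_tL^q_x$ estimates ($p<\infty$) hold, with no loss of angular or other regularity, if and only if $q<3/(1-\sqrt{1-\nu^2})$. We also prove all homogeneous Strichartz estimates, including the endpoint, for the Schrödinger operator with an attractive Coulomb potential, although its propagator decays only like $|t|^{-1}$.

## 1. Introduction

On $\mathbb R^3$ consider
$$\mathcal D=-i\alpha\cdot\nabla+m\beta-\frac{\nu}{|x|}\quad(m\ge0,\ 0<|\nu|\le1),\qquad \mathcal H=-\frac12\Delta-\frac{\nu}{|x|}\quad(\nu>0).$$
Here $\mathcal D$ is the distinguished self-adjoint realization on $L^2(\mathbb R^3;\mathbb C^4)$, recalled in §6. Let $P_c$ be the projection onto the continuous subspace; for the massless Dirac operator $P_c=1$. We write $L^pL^q=L^p(\mathbb R_t;L^q(\mathbb R^3))$ and
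$$\gamma=\sqrt{1-\nu^2},\qquad q_\nu=\frac3{1-\gamma}.$$

Cacciafesta and de Suzzoni [1] identified scaling-critical, Coulomb-type potentials as a main obstacle in the dispersive theory of the Dirac equation. They pointed out that it was unknown whether the Dirac–Coulomb flow satisfies Strichartz estimates. We answer this question.

### Previous results

Small potentials that are logarithmically better than $|x|^{-1}$ were treated by D'Ancona and Fanelli [2]. Estimates without loss are also known for the two-dimensional Aharonov–Bohm field; see [7] and its references. For the Coulomb potential, the best results I know of are the following.

* **Massless Dirac.** Cacciafesta and Séré [3] proved local smoothing. Cacciafesta, Séré and Zhang [4] and Danesi [5] proved estimates in the weaker norms $L^p_tL^q_{r^2dr}L^2(S^2)$. The range in [5] is $|\nu|<\sqrt{15}/4$, $q<q_\nu$, $1/p+2/q<1$. These give $L^pL^q$ bounds only at the cost of $1-2/q$ angular derivatives.
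* **Massive Dirac.** Cacciafesta, Danesi and Séré [6] obtained such angularly averaged estimates for $|\nu|<\sqrt{15}/4$, on the half of the continuous spectrum where the potential is repulsive. The attractive half, which describes the electron in an atom, was left open.
* **Schrödinger.** Mizutani [8] proved global Strichartz estimates in the repulsive case. Hoshiya and Taira [9] treated attractive Coulomb-like potentials in one dimension. Gao, Jia and Zhang [10] proved the sharp bound $\|e^{-it\mathcal H}P_c\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}+\nu|t|^{-1}$. This decay is too slow for the usual $TT^*$ argument to give any nontrivial global estimate on the Schrödinger-admissible line.

### New results

**Theorem 1.** *Let $0<|\nu|\le1$, $2\le p<\infty$ and $2<q<q_\nu$.*

**(a)** *If $m=0$, $\frac1p+\frac1q\le\frac12$ and $s=\frac32-\frac3q-\frac1p$, then*
$$\|e^{-it\mathcal D}f\|_{L^pL^q}\lesssim\||\mathcal D|^sf\|_2\lesssim\|f\|_{\dot H^s}.$$

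**(b)** *If $m>0$, $\frac2p+\frac3q\le\frac32$ and $s=\max\{\frac32-\frac3q-\frac1p,\ \frac12-\frac1q+\frac1p\}$, then*
$$\|e^{-it\mathcal D}P_cf\|_{L^pL^q}\lesssim\||\mathcal D|^sf\|_2\lesssim\|f\|_{H^s}.$$

**(c)** *If $f$ is orthogonal to the lowest partial waves $\kappa=\pm1$, the condition $q<q_\nu$ can be replaced by $q<\infty$.*

In particular, for $m>0$ and $|\nu|<\sqrt3/2$ the endpoint estimate $H^{5/6}\to L^2L^6$ holds.

**Theorem 2.** *Let $\nu>0$, $2\le p\le\infty$ and $\frac2p+\frac3q=\frac32$. Then, with an absolute constant $C$,*
$$\|e^{-it\mathcal H}P_cf\|_{L^pL^q}\le C\|f\|_2 .$$
*For two such pairs $(p,q)$ and $(\tilde p,\tilde q)$, the operator $F\mapsto\int_{-\infty}^te^{-i(t-t')\mathcal H}P_cF(t')\,dt'$ is bounded from $L^{\tilde p'}L^{\tilde q'}$ to $L^pL^q$ if and only if $(p,\tilde p)\ne(2,2)$.*

Theorem 1 is optimal in the following sense.

**Proposition 3.** *(i) There is $f\in C_c^\infty(\mathbb R^3\setminus\{0\})$ such that $e^{-it\mathcal D}P_cf\notin L^pL^q$ for all $p$ and all $q\ge q_\nu$.*

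*(ii) Any estimate for $e^{-it\mathcal D}P_c$ from $H^s$ or $\dot H^s$ to $L^pL^q$ implies the same estimate for the free Dirac flow.*

Apart from $q<q_\nu$, the conditions in Theorem 1 are those that the standard scaling and Knapp examples impose on the free flow.

### Method

The radial Dirac eigenfunctions are combinations of Coulomb wave functions of non-integer order [12]. Rounding the orders to integers is essentially the Furry–Sommerfeld–Maue approximation of atomic physics [11]. We show that the rounding error gains one angular derivative in the local energy norm, uniformly down to both thresholds. This gain pays for the Sobolev embedding on the sphere.

The rounded waves solve a scalar equation that retains the long-range interaction. Its spectral kernel is given by Hostler's formula [13], which is also used, in another form, in [10]. We restrict both points to one octant, which avoids the turning points and gives the free decay rate far from the nucleus.

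Closer to the nucleus the free decay rate fails. There we treat each dyadic shell by combining local energy bounds with short-time estimates, as in Staffilani–Tataru [14]. We then prove that different shells are almost orthogonal.

## 2. Setting and tools

### Energy windows

By scaling, every dyadic range of the kinetic energy $E$ will be reduced to one of two cases, each with a parameter $0<\sigma\le1$:

* **(D)** $\nu$ is the fixed charge, $0\le m\le1$, $\max(m,\sigma)=1$, and $k^2=E(E+2m)$, $Z=\nu(E+m)$.
* **(S)** $m=1$, $0<\nu\le1$, $\max(\nu,\sigma)=1$, and $k^2=2E$, $Z=\nu$.

In §§3–6 we take $E\in J=[\sigma^2/4,4\sigma^2]$, and we set $J_0=[\sigma^2/2,2\sigma^2]$. Thus $k\sim\sigma$ and $|Z|\le5$. Implicit constants may depend on $p,q$, and in case (D) on $\nu$. They do not depend on $m$, $\sigma$, $E$ or angular momenta.

Write $x=r\omega$, $A_R=\{R\le r<2R\}$, and
$$\eta=-Z/k,\qquad n=(k^2+2Z/r)^{1/2},\qquad N(r)=(\sigma^2+1/r)^{1/2}.$$
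If $\nu>0$, then $n\sim N$ for $r\gtrsim1$.

Call $(p,q)$ *admissible* if $2\le p<\infty$, $2<q<\infty$ and $2/p+3/q\le3/2$. Put
$$\theta=\max(0,\,2/p+2/q-1).$$
If $m=0$, we allow only $\theta=0$ and read $m^{-\theta}$ as $1$.

Interpolation and Bernstein's inequality in $t$ give the following fact.

**(B)** A function with time frequencies in $[-4,4]$ that is bounded in $L^\infty L^2(\Omega)$, and in $L^2L^q(\Omega)$ for each $6\le q<\infty$, is bounded in $L^pL^q(\Omega)$ for every admissible pair.

### Cited results

**(T1) Keel–Tao [15].** Let $U(t)$ be uniformly bounded operators from a Hilbert space to $L^2(\Omega)$, with $\|U(t)U(t')^*\|_{L^1\to L^\infty}\le C_*|t-t'|^{-\lambda}$ for some $\lambda>0$. If $p\ge2$, $2\le q<\infty$ and $1/p=\lambda(1/2-1/q)$, then $\|U(t)G\|_{L^pL^q}\lesssim C_*^{1/2-1/q}\|G\|$. The dependence on $C_*$ follows by rescaling time.

**(T2) Fujiwara [16].** Let $V$ be real and smooth on $\mathbb R^3$, with $|\nabla^jV|\le C_j$ for all $j\ge2$. Then $\|e^{-it(-\Delta/2+V)}\|_{L^1\to L^\infty}\le C|t|^{-3/2}$ for $0<|t|\le t_0$, where $C$ and $t_0$ depend only on the $C_j$.

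**(T3) Coulomb functions [17, 18].** For real $\ell\ge0$, let $y_\ell(E,r)=k^{-1/2}F_\ell(\eta,kr)$ be the regular Coulomb function. It solves
$$y''+\Big(k^2+\frac{2Z}r-\frac{\ell(\ell+1)}{r^2}\Big)y=0\tag{2.1}$$
and is asymptotic to a positive multiple of $r^{\ell+1}$ at $0$. As $r\to\infty$,
$$k^{1/2}y_\ell=\sin(kr-\eta\log2kr+\delta_\ell)+o(1),\qquad\delta_\ell=-\frac{\pi\ell}2+\arg\Gamma(\ell+1+i\eta),\tag{2.2}$$
and this may be differentiated in $r$. In case (S), the functions $\sqrt{2/\pi}\,y_\ell$, with $\ell\in\mathbb N_0$ and $E>0$, give the unitary eigenfunction expansion of $\mathcal HP_c$ with measure $dE$.

**(T4) Hostler's formula [13].** Let $d=|x-\tilde x|$ and $\rho_\pm=(r+\tilde r\pm d)/2$. With $P_\ell$ the Legendre polynomials,
$$\mathcal K(E,x,\tilde x):=\sum_{\ell=0}^\infty\frac{2\ell+1}{4\pi}P_\ell(\omega\cdot\tilde\omega)\frac{y_\ell(r)y_\ell(\tilde r)}{r\tilde r}=\frac{y_0(\rho_+)y_0'(\rho_-)-y_0'(\rho_+)y_0(\rho_-)}{4\pi d}.\tag{2.3}$$
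This is the imaginary part of the closed formula for the outgoing Green function of $-\Delta-2Z/r-k^2$.

## 3. Uniform bounds for Coulomb functions

**Lemma 3.1.** *Let $V\in C^1(0,\infty)$ satisfy $0\le V\le-\xi V'$. Let $W\in C^1[0,\infty)\cap C^2(0,\infty)$ be real, with*
$$W''+(1-V)W=g\in L^1,\qquad W(0)=0.$$
*Assume that $VW^2\to0$ at $0$ and $W^2+W'^2\to W_\infty^2$ at infinity. Then*
$$\sup|W'|^2+\int_0^\infty|V'|W^2\,d\xi+\sup_{X>0}\frac1X\int_0^XW^2\,d\xi\lesssim W_\infty^2+\|g\|_1^2 .\tag{3.1}$$

*Proof.* Set $M=\sup|W'|$ and $D=W_\infty^2+2M\|g\|_1$. Since $\xi V$ is nonincreasing, $V\to0$ at infinity. The function $\mathcal E=W'^2+(1-V)W^2$ satisfies
$$\mathcal E'=|V'|W^2+2gW',\qquad\mathcal E(0+)\ge0,\qquad\mathcal E(\infty)=W_\infty^2.$$
Hence $\int|V'|W^2\le D$ and $\mathcal E\le D$. It follows that $W^2\le D+VW^2\le D+\xi|V'|W^2$, so $\int_0^XW^2\le2XD$.

It remains to bound $M$. Where $V\le1$ we have $W'^2\le D$. The set $\{V>1\}$ is an interval $(0,\xi_0)$, possibly empty. Suppose that $|W'(\xi)|>\|g\|_1$ at a point of this interval. After a change of sign we may assume $W'(\xi)>0$.

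If $W(\xi)\le0$, move to the left. As long as $W\le0$ we have $W''\le g$, and therefore $W'\ge W'(\xi)-\|g\|_1>0$. This persists down to $0$ and contradicts $W(0)=0$.

So $W(\xi)>0$. The same argument to the right gives $W'(\xi_0)\ge W'(\xi)-\|g\|_1$. Thus $M\le D^{1/2}+\|g\|_1$, which implies $M\lesssim|W_\infty|+\|g\|_1$. ∎

Define
$$\|y\|_R^2=\int_R^{2R}\big(|y|^2+N(R)^{-2}|y'|^2\big)dr,\qquad\tau_R=\begin{cases}R/N(R),&\nu>0,\\ \sigma R/N(R)^2,&\nu<0.\end{cases}$$
In both cases $\tau_R\le R/N(R)$.

**Lemma 3.2.** *There is $r_0\in(0,\frac12)$ such that, for all real $\ell\ge0$:*

*(a) $\|y_\ell\|_R^2\lesssim\tau_R$ for $R\ge r_0$;*

*(b) $\|y_\ell-y_{\tilde\ell}\|_R^2\lesssim|\ell-\tilde\ell|^2\tau_R$ for $R\ge r_0$, provided $\ell,\tilde\ell\ge\frac12$ and $|\ell-\tilde\ell|\le1$;*

*(c) $|y_\ell|+r|y_\ell'|\lesssim2^{-\ell}(r/r_0)^{\ell+1}$ for $r\le r_0$.*

*Proof.* We first prove (a) and (b) for any fixed $r_0>0$.

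*Change of variables.* We transform (2.1) into $W_\ell''+(1-V_\ell)W_\ell=0$ in a new variable $\xi$. If $\nu<0$, put
$$\xi=kr,\qquad W_\ell=k^{1/2}y_\ell,\qquad V_\ell=\frac{\ell(\ell+1)}{\xi^2}+\frac{2\eta}\xi .$$
Here $\eta>0$, so $0\le V_\ell\le-\xi V_\ell'$.

If $\nu>0$, put $\xi=\int_0^rn$ and $W_\ell=n^{1/2}y_\ell$. Then $rn\le\xi\le2rn$. With $\mu=2Z/(rn^2)\in(0,1)$ one computes
$$V_\ell=\frac{\ell(\ell+1)+c(\mu)}{(rn)^2},\qquad c(\mu)=-r^2n^{1/2}\partial_r^2n^{-1/2}=\frac{\mu(8-5\mu)}{16}.\tag{3.2}$$
We have $r\partial_r\mu=-\mu(1-\mu)$, and
$$r\partial_r\log\big((rn)^2\big)=2-\mu,\qquad r\partial_r\log c=(1-\mu)\frac{10\mu-8}{8-5\mu}\le\frac23(1-\mu).$$
Therefore $-r\partial_rV_\ell\ge V_\ell$, and again $0\le V_\ell\le-\xi V_\ell'$.

In both cases
$$V_\ell\ge\ell(\ell+1)\xi^{-2},\qquad|V_\ell-V_{\tilde\ell}|\le4|\ell-\tilde\ell|(\ell+\tilde\ell+1)\xi^{-2}.\tag{3.3}$$
Near $0$, $W_\ell$ behaves like $\xi^{\ell+1}$ in the first case and like $\xi^{2\ell+3/2}$ in the second. Lemma 3.1 thus applies to $W_\ell$, with $g=0$ and $W_\infty=1$.

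*Differences.* Lemma 3.1 also applies to $W=W_\ell-W_{\tilde\ell}$, with $V=V_\ell$ and $g=(V_\ell-V_{\tilde\ell})W_{\tilde\ell}$. Since
$$|\partial_\ell\arg\Gamma(\ell+1+i\eta)|=\sum_{j\ge1}\frac{|\eta|}{(\ell+j)^2+\eta^2}\le\frac\pi2,$$
(2.2) gives $|W_\infty|\le\pi|\ell-\tilde\ell|$.

Let $X^2=\tilde\ell(\tilde\ell+1)/2$, so $X\sim\tilde\ell$. On $(0,X]$ we have $V_{\tilde\ell}\ge2$. Hence $W_{\tilde\ell}$ is positive and convex there, with $W_{\tilde\ell}''\ge X^2\xi^{-2}W_{\tilde\ell}$. Using (3.1) for $W_{\tilde\ell}$,
$$\int_0^X\frac{W_{\tilde\ell}}{\xi^2}\,d\xi\le\frac{W_{\tilde\ell}'(X)}{X^2}\lesssim X^{-2},\qquad\int_X^\infty\frac{|W_{\tilde\ell}|}{\xi^2}\,d\xi\lesssim X^{-1}.$$
The second bound is Cauchy–Schwarz on dyadic intervals. By (3.3), $\|g\|_1\lesssim|\ell-\tilde\ell|$.

*Return to $r$.* Let $y$ be $y_\ell$ or $(y_\ell-y_{\tilde\ell})/|\ell-\tilde\ell|$. For the corresponding $W$, the left side of (3.1) is $O(1)$.

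If $\nu>0$, then
$$\int_R^{2R}y^2dr\lesssim N(R)^{-2}\xi(2R)\lesssim R/N(R),\qquad|y'|\lesssim N^{1/2}+|y|/r.$$
Since $1/r\lesssim N$, this gives $\|y\|_R^2\lesssim\tau_R$.

If $\nu<0$, then $\eta\sim1/\sigma$. The three terms of (3.1) give
$$|y'|^2\lesssim\sigma,\qquad\int_0^\infty y^2r^{-2}dr\lesssim\sigma,\qquad\int_R^{2R}y^2dr\lesssim R/\sigma.$$
Since $\tau_R\sim\min(\sigma R^2,R/\sigma)$, this proves (a) and (b).

*Proof of (c).* Write $y_\ell=c_\ell r^{\ell+1}\Sigma(r)$ with $\Sigma=\sum a_jr^j$ and $a_0=1$. The recursion
$$j(j+2\ell+1)a_j=-2Za_{j-1}-k^2a_{j-2}$$
gives $|a_j|\le C^j$ uniformly. So there is an absolute $r_*\in(0,1]$ with $|\Sigma-1|+r|\Sigma'|\le\frac12$ on $[0,2r_*]$. Part (a) with $R=r_*$ gives $c_\ell r_*^{\ell+1}\lesssim1$. Take $r_0=r_*/4$. ∎

## 4. The scalar kernel

A dot denotes $\partial_E$. We write $f=\mathcal O(M)$ if $|(\sigma^2\partial_E)^jf|\lesssim M$ on $J$ for $j=0,1,2$.

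**Lemma 4.1.** *There is $C_1\ge1$ with the following property. Let $r\ge C_1$ if $\nu>0$, and $r\ge C_1\sigma^{-2}$ if $\nu<0$. Then $y_0=\operatorname{Im}h$, where $h=ae^{iS}$ solves $h''+n^2h=0$, the phase $S$ is real, and $\partial_rS=n$. With $z=h'/h$,*
$$a=\mathcal O(N^{-1/2}),\qquad z=\mathcal O(N),\qquad\partial_rz=\mathcal O(N/r),\tag{4.1}$$
$$\dot n\sim1/N,\qquad\dot n=\mathcal O(1/N),\qquad-\ddot n\gtrsim m^2/N^3,\tag{4.2}$$
$$\dot S\sim r/N,\qquad\dot S=\mathcal O(r/N),\qquad-\ddot S\gtrsim m^2r/N^3.\tag{4.3}$$

*Proof.* We use the complex Liouville–Green method [19]. Let $b=C_0$ if $\nu>0$ and $b=C_0\sigma^{-2}$ if $\nu<0$, with $C_0$ large. Let $E$ range over a complex $\varepsilon\sigma^2$-neighbourhood of $J$, with $\varepsilon$ small and fixed. Let $r$ range over $\{\operatorname{Re}r>b/2,\ \operatorname{Im}r>-\operatorname{Re}r\}$.

On this domain $n$ is holomorphic and $\operatorname{Re}n\sim|n|\sim N(|r|)$, uniformly for large $C_0$. For $\nu>0$ this holds because $\arg k^2$ and $\arg Z$ are small and $|\arg r|<\pi/2$. For $\nu<0$ it holds because $|2Z/r|\le|k|^2/2$.

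Let $S_0=\int_b^rn$, and let $c=c(\mu)$ be as in (3.2). The function $n^{-1/2}e^{iS_0}Y$ solves $h''+n^2h=0$ if
$$Y(r)=1+\int_r^{r+i\infty}\frac{e^{2i(S_0(\tilde r)-S_0(r))}-1}{2i}\,\frac{c\,Y(\tilde r)}{\tilde r^2n(\tilde r)}\,d\tilde r .$$
On the vertical ray the exponential has modulus at most $1$, and $|c/(\tilde r^2n)|\lesssim|\tilde r|^{-3/2}$. For large $C_0$, iteration gives a solution holomorphic in $(E,r)$, with $|Y-1|\le C|r|^{-1/2}\le\frac12$. Fix such a $C_0$.

For real $(E,r)$, (2.2) shows that $y_0=\operatorname{Im}h$ with
$$h=n^{-1/2}Ye^{i(S_0+\delta)},\qquad\delta(E)=\lim_{r\to\infty}(kr-\eta\log2kr+\delta_0-S_0).$$
Cauchy's estimates give (4.1) for $r\ge b$, with $n^{-1/2}Y$ in place of $a$.

In case (S), $\dot n=1/n$ and $\ddot n=-1/n^3$. In case (D),
$$\dot n=\frac{E+m+\nu/r}{n},\qquad\ddot n=-\frac{m^2+\nu^2/r^2}{n^3}.$$
Together with Cauchy's estimates, this proves (4.2) for $r\ge b$. Integration in $r$ proves (4.3) for $S_0$ when $r\ge2b$.

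It remains to treat $\delta$. Let $\Theta(\eta)=\arg\Gamma(1+i\eta)-\eta\log|\eta|+\eta$. By Stirling's formula, every $(\eta\partial_\eta)^j\Theta$ is bounded on $\mathbb R\setminus\{0\}$.

If $\nu>0$, then
$$\int_0^rn=rn+2|\eta|\operatorname{arsinh}\sqrt{k^2r/(2Z)},$$
and therefore $\delta=\Theta(\eta)+\int_0^bn=\mathcal O(1)$. We take $S=S_0$ and absorb $e^{i\delta}$ into $a$.

If $\nu<0$, then
$$\delta=\Theta(\eta)+kb-\eta+\eta\log\frac{\eta}{2kb}-\int_b^\infty\Big(n-k+\frac\eta r\Big)dr.$$
The terms after $\Theta$ are holomorphic in $E$ and of size $O(1/\sigma)$. Hence $\dot\delta=\mathcal O(\sigma^{-3})$. If $\sigma=1$, we again absorb $e^{i\delta}$ into $a$. If $\sigma<1$, then $m=1$ and we take $S=S_0+\delta$. For $r\ge C_1\sigma^{-2}$ we have $\dot S_0\gtrsim C_1\sigma^{-3}$ and $-\ddot S_0\gtrsim C_1\sigma^{-5}$. So (4.3) holds when $C_1$ is large. ∎

Fix a real cutoff $\chi(E)=\chi_1(E/\sigma^2)$ that is smooth, supported in the interior of $J$, and equal to $1$ on $J_0$. Put
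$$K(t,x,\tilde x)=\int e^{-itE}\chi(E)^2\mathcal K(E,x,\tilde x)\,dE,\qquad R_\sigma=4C_1\sigma^{-2}.$$

**Lemma 4.2.** *Let $\Omega$ be one of the eight coordinate octants.*

*(a) If $x,\tilde x\in\Omega$ and $r,\tilde r\ge R_\sigma$, then $|K|\lesssim\min\big(\langle t\rangle^{-1},\,m^{-1}\langle t\rangle^{-3/2}\big)$.*

*(b) If $\nu>0$, $m=1$, $4C_1\le\tilde R\le R/4$ and $R\le2R_\sigma$, then*
$$\int_{\mathbb R}\ \sup_{x\in\Omega\cap A_R,\ \tilde x\in\Omega\cap A_{\tilde R}}|K(t,x,\tilde x)|\,dt\lesssim(R/\tilde R)^{1/4}R^{-3/4}.$$

*Proof.* We have $\max(r,\tilde r)\le\rho_+\le r+\tilde r$ and $\rho_+\rho_-=(r\tilde r+x\cdot\tilde x)/2$. Since $x\cdot\tilde x\ge0$,
$$\tfrac14\min(r,\tilde r)\le\rho_-\le\min(r,\tilde r).$$
So Lemma 4.1 applies at both $\rho_+$ and $\rho_-$. Let subscripts $\pm$ denote evaluation at these points. By (2.3),
$$8\pi\mathcal K=\operatorname{Re}\Big[h_+\bar h_-\frac{\bar z_--z_+}{d}\Big]-\operatorname{Re}\Big[h_+h_-\frac{z_--z_+}{d}\Big].\tag{4.4}$$

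For the first term set $L=d$ and $\Phi=S_+-S_-$. For the second set $L=\rho_+$ and $\Phi=S_++S_-$. Put $B=(N_-/N_+)^{1/2}$. Each term has the form $\operatorname{Re}(\mathcal Ae^{i\Phi})$, where
$$\mathcal A=\mathcal O(B/L),\qquad\dot\Phi\sim L/N_+,\qquad\dot\Phi=\mathcal O(L/N_+),\qquad-\ddot\Phi\gtrsim m^2L/N_+^3 .$$
For the first phase, integrate (4.2) over $[\rho_-,\rho_+]$; here $N\ge N_+$ throughout, and $N\sim N_+$ on the upper half. For the second phase use (4.3). The amplitude bounds follow from (4.1). For the second amplitude we use the bound on $\partial_rz$ if $\rho_-\ge\rho_+/2$, and $d\sim\rho_+$ otherwise.

Unless $|t|\sim L/N_+$, we have $|t\pm\dot\Phi|\gtrsim|t|+L/N_+$, and we may integrate by parts twice. If $|t|\sim L/N_+$, we use the trivial bound and van der Corput's lemma. The contribution of either term to $K$ is therefore at most a constant times
$$\frac BL\Big[\sigma^2\langle\sigma^2t\rangle^{-2}+\mathbf 1_{|t|\sim L/N_+}\min\big(\sigma^2,\ m^{-1}L^{-1/2}N_+^{3/2}\big)\Big].\tag{4.5}$$

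In case (b), $L\sim R$, $N_+\sim R^{-1/2}$ and $B\sim(R/\tilde R)^{1/4}$. So (4.5) is at most a constant times
$$B\big[R^{-1}\sigma^2\langle\sigma^2t\rangle^{-2}+R^{-9/4}\mathbf 1_{|t|\sim R^{3/2}}\big],$$
and integration in $t$ proves (b).

In case (a), $N_\pm\sim\sigma$ and $B\sim1$. If $L\ge1/\sigma$, then (4.5) is at most a constant times
$$\sigma^3\langle\sigma^2t\rangle^{-2}+\mathbf 1_{|t|\gtrsim1}\min(\sigma|t|^{-1},m^{-1}|t|^{-3/2}).$$
This suffices, because $\sigma^3\langle\sigma^2t\rangle^{-2}\lesssim\langle t\rangle^{-3/2}$.

Only the first term of (4.4) with $d<1/\sigma$ remains. Its numerator $\operatorname{Re}(h_+\bar h_-'-h_+'\bar h_-)$ vanishes when $\rho_+=\rho_-$. So this term equals
$$\frac1d\int_{\rho_-}^{\rho_+}\operatorname{Re}\big[(z\bar z_-+n^2)h\bar h_-\big]dr=\mathcal O(\sigma).$$
Here we used $e^{i(S-S_-)}=\mathcal O(1)$, which follows from (4.2) and $d<1/\sigma$. Its contribution to $K$ is again $O(\sigma^3\langle\sigma^2t\rangle^{-2})$. ∎

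## 5. Strichartz estimates for the scalar model

For $G\in L^2(J\times S^2)$, let $G_\ell$ be its component in the spherical harmonics of degree $\ell$. Define
$$\phi_G(E,x)=\sum_{\ell=0}^\infty\frac{y_\ell(E,r)}rG_\ell(E,\omega),\qquad TG(t,x)=\int e^{-itE}\chi(E)\phi_G(E,x)\,dE.$$

**Proposition 5.1.** *For every admissible pair, $\|TG\|_{L^pL^q}\lesssim m^{-\theta}\|G\|_2$.*

*Proof.* By density, assume that $G$ is continuous and contains finitely many harmonics. Then $\phi_G\in H^2_{\rm loc}(\mathbb R^3)$ and
$$(\Delta+k^2+2Z/r)\phi_G=0.\tag{5.1}$$
Plancherel's theorem in $t$ and Lemma 3.2(a) give, for $R\ge r_0$,
$$\|TG\|_{L^2L^2(A_R)}+N(R)^{-1}\|\partial_rTG\|_{L^2L^2(A_R)}\lesssim\tau_R^{1/2}\|G\|_2.\tag{5.2}$$
Writing $T(t)G=TG(t,\cdot)$, the kernel of $T(t)T(t')^*$ is $K(t-t',x,\tilde x)$.

**Step 1: $\|TG\|_{L^\infty L^2}\lesssim\|G\|_2$.** In case (S) this follows from (T3). In case (D), let $u=e^{-imt}T(G/(E+m))$. Then $|u_t|=|TG|$, and (5.1) gives
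$$u_{tt}-\Delta u+m^2u=2i\nu r^{-1}u_t.$$
The product of the right side with $\bar u_t$ is purely imaginary. Hence $\mathcal E=|u_t|^2+|\nabla u|^2+m^2|u|^2$ satisfies $\partial_t\mathcal E=2\operatorname{div}\operatorname{Re}(\bar u_t\nabla u)$.

By the Riemann–Lebesgue lemma, the energy in any ball tends to $0$ as $t\to-\infty$. Use a radial cutoff that equals $1$ for $r\le R$ and vanishes for $r\ge2R$. By (5.2),
$$\int_{r\le R}\mathcal E(t)\,dx\lesssim R^{-1}\|u_t\|_{L^2L^2(A_R)}\|\partial_ru\|_{L^2L^2(A_R)}\lesssim\frac{N(R)\tau_R}R\|G\|_2^2\le\|G\|_2^2.$$
Let $R\to\infty$.

**Step 2: the region $r\ge R_\sigma$.** Define $\lambda\in(0,\frac32]$ by $1/p=\lambda(1/2-1/q)$. On each octant, Lemma 4.2(a) gives $|K|\lesssim m^{-2(\lambda-1)_+}|t|^{-\lambda}$. Since $2(\lambda-1)_+(1/2-1/q)=\theta$, Step 1 and (T1) give the required bound on this region.

The remaining steps treat $r\le R_\sigma$. The main estimate is
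$$\|TG\|_{L^2L^6(r\le2R_\sigma)}\lesssim\|G\|_2.\tag{5.3}$$

**Step 3: a fixed ball.** By (5.1) and Hardy's inequality, the Caccioppoli inequality
$$\|\phi_G\|_{H^1(r\le R)}\le C_R\|\phi_G\|_{L^2(r\le2R)}$$
holds. Together with Lemma 3.2(a),(c), Plancherel's theorem and Sobolev's inequality, it bounds $TG$ in $L^2L^6$ on any ball of fixed radius about $0$. This proves (5.3) when $\sigma=1$.

In Steps 4 and 5 we may therefore assume $m=1$ and consider only dyadic $R$ with $4C_1\le R\le2R_\sigma$. For these $R$ we have $N(R)\sim R^{-1/2}$ and $\sigma^2\lesssim1/R$.

**Step 4: one shell.** By (5.1), $v=TG$ solves $(i\partial_t+\frac12\Delta+\nu/r)v=Q$. Here $Q=0$ in case (S), and
$$Q=-\tfrac12T(E^2G)-\nu r^{-1}T(EG)$$
in case (D).

Choose real $\zeta\in C_c^\infty(\frac12,4)$ equal to $1$ on $[1,2]$, and real $\tilde\zeta\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac12,4]$. Put $v_R=\zeta(r/R)v$ and $V_R=-\nu\tilde\zeta(r/R)/r$. Then $(i\partial_t+\frac12\Delta-V_R)v_R=Q_R$, where by (5.2)
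$$\|Q_R\|_{L^2L^2}\lesssim\Big(\sigma^4+\frac{\sigma^2}R+\frac1{R^2}+\frac{N(R)}R\Big)\tau_R^{1/2}\|G\|_2\lesssim R^{-3/2}\tau_R^{1/2}\|G\|_2.$$

Rescale space by $R^{3/4}$ and time by $R^{3/2}$. The potential becomes $R^{3/2}V_R(R^{3/4}\,\cdot)$. Its derivatives of order $j\ge2$ are $O(R^{1/2-j/4})$, hence uniformly bounded. By (T2), (T1) and Duhamel's formula, on any interval $I$ of length $R^{3/2}$,
$$\|v_R\|_{L^2(I)L^6}\lesssim\inf_{t\in I}\|v_R(t)\|_2+\|Q_R\|_{L^1(I)L^2}\le R^{-3/4}\|v_R\|_{L^2(I)L^2}+R^{3/4}\|Q_R\|_{L^2(I)L^2}.$$
Squaring and summing over a partition of $\mathbb R$ gives
$$\|TG\|_{L^2L^6(A_R)}\lesssim R^{-3/4}\tau_R^{1/2}\|G\|_2\lesssim\begin{cases}(\sigma^2R)^{1/4}\|G\|_2,&\nu<0,\\ \|G\|_2,&\nu>0.\end{cases}\tag{5.4}$$
For $\nu<0$ this is summable over dyadic $R\le2R_\sigma$, and (5.3) follows.

**Step 5: almost orthogonality for $\nu>0$.** Fix an octant $\Omega$ and let $T_R=\mathbf 1_{\Omega\cap A_R}T$. For $\tilde R\le R/4$, Lemma 4.2(b) and (5.2) give
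$$\|T_RT_{\tilde R}^*\|_{L^2L^1\to L^2L^\infty}\lesssim(R/\tilde R)^{1/4}R^{-3/4},\qquad\|T_RT_{\tilde R}^*\|_{L^2L^2\to L^2L^2}\lesssim(R\tilde R)^{3/4}.$$
Interpolation with weights $\frac23$ and $\frac13$ yields
$$\|T_RT_{\tilde R}^*\|_{L^2L^{6/5}\to L^2L^6}\lesssim(\tilde R/R)^{1/12}.$$
By (5.4) this also holds for $\tilde R\sim R$, and the case $\tilde R\ge4R$ is symmetric. Schur's test now gives
$$\Big\|\sum_RT_R^*F\Big\|_2^2\lesssim\sum_R\|F\|^2_{L^2L^{6/5}(A_R)}\le\|F\|_{L^2L^{6/5}}^2,$$
where the last step uses $\ell^{6/5}\subset\ell^2$. Duality and summation over the octants prove (5.3).

**Step 6: other exponents.** Let $B_x$ be the unit ball centred at $x$, where $|x|\le R_\sigma$. Interior elliptic estimates and $W^{2,7/4}\subset L^\infty$ give
$$|v(t,x)|\lesssim\|v(t)\|_{L^{7/4}(B_x)}+\|\Delta v(t)\|_{L^{7/4}(B_x)}.$$
We have $\Delta v=-T(k^2G)-2r^{-1}T(ZG)$, and $1/r$ is uniformly bounded in $L^{42/17}(B_x)$. Hölder's inequality and (5.3), applied to $G$, $k^2G$ and $ZG$, give
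$$\|v\|_{L^2L^\infty(r\le R_\sigma)}\lesssim\|G\|_2.$$
Together with (5.3), Step 1 and (B), this bounds every admissible norm on $r\le R_\sigma$ by $C\|G\|_2$. ∎

## 6. From the model to the Dirac equation

### Partial waves

We recall the standard decomposition [20, §4.6]. The space $L^2(S^2;\mathbb C^4)$ has an orthonormal basis $\Xi^1_{\kappa j},\Xi^2_{\kappa j}$, indexed by $\kappa\in\mathbb Z\setminus\{0\}$ and $1\le j\le2|\kappa|$. The entries of $(\Xi^1_{\kappa j},\Xi^2_{\kappa j})$ are spherical harmonics of degrees $(|\kappa|,|\kappa|-1)$ if $\kappa>0$, and $(|\kappa|-1,|\kappa|)$ if $\kappa<0$.

For a function $r^{-1}U\cdot\Xi_{\kappa j}=r^{-1}(U_1\Xi^1_{\kappa j}+U_2\Xi^2_{\kappa j})$, the eigenvalue equation for $\mathcal D$ at energy $m+E$ is
$$U'=\Big(M-\frac\Lambda r\Big)U,\qquad M=\begin{pmatrix}0&E+2m\\-E&0\end{pmatrix},\quad\Lambda=\begin{pmatrix}\kappa&-\nu\\\nu&-\kappa\end{pmatrix}.\tag{6.1}$$
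Let $\gamma_\kappa=\sqrt{\kappa^2-\nu^2}$. Up to a scalar, there is exactly one nonzero solution that is $O(r^{\gamma_\kappa})$ at $0$. A boundary condition is needed only when $|\kappa|=1$ and $|\nu|>\sqrt3/2$. The distinguished realization is the one whose boundary condition this solution satisfies. Its domain contains $H^1$.

For $E>0$, let $U_\kappa(E,r)$ be this solution, taken real and with the usual energy normalization
$$\lim_{R\to\infty}\frac1R\int_0^R|U_\kappa|^2dr=\frac{E+m}{\pi k}.\tag{6.2}$$
We use the classical eigenfunction expansion; see [21] for $m>0$ and [3, 22] for $m=0$. It states that $P_c=\mathbf 1_{|\mathcal D|>m}$, and that the formula
$$e^{-it(\mathcal D-m)}f=\frac1r\sum_{\kappa,j}\int_0^\infty e^{-itE}g_{\kappa j}(E)\,U_\kappa(E,r)\cdot\Xi_{\kappa j}(\omega)\,dE\tag{6.3}$$
holds, with a unitary correspondence between $f\in\operatorname{Ran}\mathbf 1_{\mathcal D>m}$ and $(g_{\kappa j})\in\ell^2L^2(0,\infty)$.

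### The gain of an angular derivative

We work in case (D). Let $(\ell_1,\ell_2)$ denote the degrees of $(\Xi^1_{\kappa j},\Xi^2_{\kappa j})$.

**Lemma 6.1.** *There are uniformly bounded coefficients $b^1_\kappa(E),b^2_\kappa(E)$ such that $U^0_\kappa=(b^1_\kappa y_{\ell_1},\,b^2_\kappa y_{\ell_2})$ satisfies*
$$\|U_\kappa-U_\kappa^0\|_R\lesssim|\kappa|^{-1}\tau_R^{1/2}\qquad(R\ge r_0).\tag{6.4}$$
*Moreover,*
$$|U_\kappa|+r|U_\kappa'|\lesssim2^{-|\kappa|}(r/r_0)^{\gamma_\kappa}\qquad(r\le r_0).\tag{6.5}$$

*Proof.* We have $M^2=-k^2$, $\Lambda^2=\gamma_\kappa^2$ and $M\Lambda+\Lambda M=2Z$. Therefore
$$\Big(\partial_r\pm\big(M-\tfrac\Lambda r\big)\Big)\Big(\partial_r\mp\big(M-\tfrac\Lambda r\big)\Big)=\partial_r^2+k^2+\frac{2Z}r-\frac{\gamma_\kappa^2\pm\Lambda}{r^2}.\tag{6.6}$$

*The case $|\kappa|\ge2$.* The projections $\Pi_\pm=\frac12(1\pm\Lambda/\gamma_\kappa)$ are uniformly bounded. By (6.6) with the upper signs, $\Pi_+U_\kappa$ and $\Pi_-U_\kappa$ solve (2.1) with $\ell=\gamma_\kappa$ and $\ell=\gamma_\kappa-1$ respectively. Both orders exceed $\frac12$, and both functions vanish at $0$. Hence
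$$U_\kappa=y_{\gamma_\kappa}c_++y_{\gamma_\kappa-1}c_-,\qquad c_\pm(E)\in\operatorname{Ran}\Pi_\pm .$$
The mean of $y_\ell^2$ at infinity is $1/(2k)$, so (6.2) gives $|c_\pm|\lesssim1$. Lemma 3.2(c) then gives (6.5).

Let $\Pi^0_\pm=\frac12\big(1\pm\operatorname{sgn}(\kappa)\operatorname{diag}(1,-1)\big)$ and set
$$U^0_\kappa=y_{|\kappa|}\Pi^0_+c_++y_{|\kappa|-1}\Pi^0_-c_-.$$
This has the required form for both signs of $\kappa$. Since $\|\Pi_\pm-\Pi^0_\pm\|\lesssim1/|\kappa|$ and $0\le|\kappa|-\gamma_\kappa\le1/|\kappa|$, Lemma 3.2(a),(b) gives (6.4).

*The case $|\kappa|=1$.* Take $U^0_\kappa=0$. Let $e_0$ be a real unit vector with $\Lambda e_0=-\gamma e_0$; it exists also when $\gamma=0$. Its second component is nonzero because $\nu\ne0$. Hence $|Me_0|\gtrsim1$.

By (6.6) with the lower signs,
$$U_\kappa=c_0(E)\Big(\partial_r+\frac\gamma r+M\Big)y_\gamma e_0,\tag{6.7}$$
because the right side solves (6.1) and behaves like $r^\gamma$ at $0$. The normalization (6.2) reads
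$$c_0^2\,(k^2+|Me_0|^2)=2(E+m)/\pi,$$
so $|c_0|\lesssim1$. By (2.1), $|y_\gamma''|\lesssim N^2|y_\gamma|$ for $r\ge r_0$, where also $N\lesssim1$. For $r\le r_0$ we have $|y_\gamma''|\lesssim r^{-2}|y_\gamma|$. Now (6.4) and (6.5) follow from (6.7) and Lemma 3.2(a),(c). ∎

**Proposition 6.2.** *In case (D), let $f=\mathbf 1_{J_0}(\mathcal D-m)f$. For every admissible pair with $q<q_\nu$,*
$$\|e^{-it\mathcal D}f\|_{L^pL^q}\lesssim m^{-\theta}\|f\|_2 .$$
*If the channels $\kappa=\pm1$ are absent, the restriction $q<q_\nu$ is not needed.*

*Proof.* Let $u$ be the function (6.3), and let $v$ be obtained from it by replacing $U_\kappa$ with $U^0_\kappa$. Then $v=TG$ componentwise, where
$$G=\sum_{\kappa,j}g_{\kappa j}\,(b^1_\kappa\Xi^1_{\kappa j}+b^2_\kappa\Xi^2_{\kappa j}),\qquad\|G\|_2\lesssim\|f\|_2.$$
Proposition 5.1 gives the required bound for $v$. Step 1 of its proof shows that $w=u-v$ satisfies $\|w\|_{L^\infty L^2}\lesssim\|f\|_2$.

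*The region $r\ge r_0$.* Put $\varphi(t,r)=\|rw(t,r\,\cdot)\|_{H^1(S^2)}$. The factor $|\kappa|^{-1}$ in (6.4) cancels the angular derivative. By orthogonality and Plancherel's theorem,
$$\int\|\varphi(t)\|_R^2\,dt\lesssim\frac R{N(R)}\|f\|_2^2.$$
We use $H^1(S^2)\subset L^q(S^2)$, and then the one-dimensional Gagliardo–Nirenberg inequality on $[R,2R]$, noting that $RN(R)\gtrsim1$:
$$\|w(t)\|_{L^q(A_R)}\lesssim R^{\frac2q-1}\|\varphi(t)\|_{L^q(R,2R)}\lesssim R^{\frac2q-1}N(R)^{\frac12-\frac1q}\|\varphi(t)\|_R.\tag{6.8}$$
Since $N(R)\ge R^{-1/2}$,
$$\|w\|_{L^2L^q(A_R)}\lesssim R^{\frac2q-\frac12}N(R)^{-\frac1q}\|f\|_2\le R^{\frac5{2q}-\frac12}\|f\|_2 .$$
For $6\le q<\infty$ this is summable over $R=2^ir_0$, $i\ge0$. By (B), every admissible norm of $w$ on $r\ge r_0$ is $O(\|f\|_2)$.

*The region $r\le r_0$.* Apply the argument of (6.8) to $u$ itself on $A_R$, $R\le r_0/2$. Replace $N(R)$ by $1/R$ throughout, and use (6.5) in place of (6.4). This gives
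$$\|u\|_{L^2L^q(A_R)}\lesssim R^{\frac2q-1}R^{\frac1q-\frac12}R^{\gamma+\frac12}\|f\|_2=R^{\frac3q+\gamma-1}\|f\|_2.$$
The exponent is positive exactly when $q<q_\nu$, and then the dyadic sum converges. If the channels $\kappa=\pm1$ are absent, $\gamma$ is replaced by $\gamma_2>1$, and the sum converges for all $q<\infty$. Bernstein's inequality in $t$ passes from $L^2L^q$ to $L^pL^q$. ∎

## 7. Proofs of the main results

We sum the energy windows by Littlewood–Paley theory in time. If $u_j$ has time frequencies of modulus in $[2^{j-1},2^{j+1}]$ and $2\le p,q<\infty$, then
$$\Big\|\sum_ju_j\Big\|_{L^pL^q}\lesssim\Big\|\Big(\sum_j|u_j|^2\Big)^{1/2}\Big\|_{L^pL^q}\le\Big(\sum_j\|u_j\|_{L^pL^q}^2\Big)^{1/2}.\tag{7.1}$$
For $p=q$, the first inequality is the scalar Littlewood–Paley inequality integrated in $x$. The vector-valued Calderón–Zygmund theorem [23] extends it to all $1<p<\infty$. The second inequality is Minkowski's.

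Fix $0\le\psi\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}E)=1$ for $E>0$.

### Proof of Theorem 1

The unitary matrix $\alpha_1\alpha_2\alpha_3\beta$ anticommutes with all four Dirac matrices. It conjugates $\mathcal D$ with charge $\nu$ to $-\mathcal D$ with charge $-\nu$, and it preserves the boundary condition. So it suffices to treat $f\in\operatorname{Ran}\mathbf 1_{\mathcal D>m}$, for both signs of $\nu$. By scaling, assume $m\in\{0,1\}$.

Let $f_j=\psi(2^{-j}(\mathcal D-m))f$ and $u_j=e^{-it(\mathcal D-m)}f_j$.

If $m=1$ and $j\le0$, Proposition 6.2 with $\sigma^2=2^j$ gives $\|u_j\|_{L^pL^q}\lesssim\|f_j\|_2$.

In all other cases, dilation by $2^j$ reduces to $\sigma=1$, with mass $2^{-j}m$ and the same charge. Proposition 6.2 then gives
$$\|u_j\|_{L^pL^q}\lesssim2^{j(\frac32-\frac3q-\frac1p+\theta)}\|f_j\|_2=2^{js}\|f_j\|_2.$$

In every case $\|u_j\|_{L^pL^q}\lesssim\||\mathcal D|^sf_j\|_2$. Now (7.1) proves the first inequalities in (a) and (b), as well as their extension (c).

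It remains to compare norms. Note that $0<s<\frac32$. Let $X^s=\dot H^s$ if $m=0$ and $X^s=H^s$ if $m>0$. Hardy's inequality gives $\|\mathcal Df\|_2\lesssim\|f\|_{X^1}$. By interpolation, $\||\mathcal D|^sf\|_2\lesssim\|f\|_{X^s}$ for $0\le s\le1$.

For $1<s<\frac32$, put $1/q_0=1/2+(2-s)/3$. The Sobolev and Hölder inequalities in Lorentz spaces give
$$\|f/r\|_{\dot H^{s-1}}\lesssim\|r^{-1}\nabla f\|_{L^{q_0,2}}+\|r^{-2}f\|_{L^{q_0,2}}\lesssim\|f\|_{\dot H^s}.$$
Hence $\||\mathcal D|^sf\|_2\lesssim\|\mathcal Df\|_{X^{s-1}}\lesssim\|f\|_{X^s}$. ∎

### Proof of Theorem 2

The estimate is invariant under the scaling that changes $\nu$, so assume $\nu=1$. Let $f_j=\psi(2^{-j}\mathcal H)f$. For $j\le0$ we are in case (S) with $\sigma^2=2^j$. For $j>0$, scaling reduces to case (S) with $\sigma=1$ and charge $2^{-j/2}$.

By (T3), the solution then has the form $TG$, with $\|G\|_2$ comparable to the norm of its datum. Proposition 5.1 gives $\|e^{-it\mathcal H}f_j\|_{L^2L^6}\lesssim\|f_j\|_2$, uniformly in $j$. The endpoint estimate follows from (7.1). The other exponents follow by interpolation with $L^\infty L^2$.

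If $(p,\tilde p)\ne(2,2)$, then $\tilde p'<p$. The retarded estimate follows from duality and the Christ–Kiselev lemma [24].

Suppose that it held for $p=\tilde p=2$. Take a nonzero radial $\phi\ge0$ in $C_c^\infty$, supported close to $0$. By [17],
$$y_0'(E,0)^2=\frac{2\pi\eta k}{e^{2\pi\eta}-1}\longrightarrow2\pi\nu\qquad(E\downarrow0).$$
Together with the power series in Lemma 3.2(c), this shows that the spectral density $\varrho(E)$ of $P_c\phi$ is bounded below for small $E>0$.

Testing the retarded estimate on $\phi$ shows that convolution with $\mathbf 1_{t>0}\langle e^{-it\mathcal H}P_c\phi,\phi\rangle$ would be bounded on $L^2(\mathbb R)$. But at energy $-\varepsilon<0$, its Fourier multiplier has modulus $\int_0^\infty\varrho(E)(E+\varepsilon)^{-1}dE$. This tends to infinity as $\varepsilon\downarrow0$, a contradiction. ∎

### Proof of Proposition 3

(i) By density, there is $f\in C_c^\infty(\mathbb R^3\setminus\{0\})$ in a single channel with $\kappa=1$ such that $\mathbf 1_{\mathcal D>m}f\ne0$. Choose $\psi_0\in C_c^\infty(0,\infty)$ with $\psi_0(\mathcal D-m)f\ne0$.

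If $e^{-it\mathcal D}P_cf\in L^pL^q$, then convolution in time shows that $u=e^{-it(\mathcal D-m)}\psi_0(\mathcal D-m)f$ also belongs to $L^pL^q$. By (6.3) and (6.7),
$$u(t,x)=r^{\gamma-1}\big(b(t)\,e_0\cdot\Xi_{1j}(\omega)+O(r)\big)\qquad(r\to0).$$
Here $b$ is the Fourier transform of a nonzero compactly supported function, so it vanishes only on a discrete set. For $q\ge q_\nu$, the function $r^{\gamma-1}$ is not in $L^q$ near $0$. Hence $u(t)\notin L^q$ for almost every $t$, a contradiction.

(ii) Let $\mathcal D_a$ be the operator with the nucleus moved to $a\in\mathbb R^3$. By translation invariance of the norms, it satisfies the assumed estimate with the same constant. As $|a|\to\infty$, $\mathcal D_a$ converges to the free Dirac operator on the core $C_c^\infty$ of the latter, and hence in the strong resolvent sense.

The free operator has no spectral mass on $[-m,m]$. Therefore $e^{-it\mathcal D_a}\mathbf 1_{|\mathcal D_a|>m}f$ converges in $L^2$ to the free solution for each $t$. Fatou's lemma gives the free estimate. ∎
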